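\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\journal{}

\begin{document}

\begin{frontmatter}

\title{Pointwise $C^{\infty}$ Regularity at Singular Points and Generic Regularity for Nonlinear Obstacle Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the singular set in obstacle problems for smooth convex fully nonlinear operators and for quasilinear operators. Outside a set of Hausdorff dimension at most $n-2$, the solution has an expansion of every order at the singular points, and these points lie on countably many $C^\infty$ hypersurfaces. We also prove Schaeffer's conjecture on generic regularity for the fully nonlinear and the minimal surface obstacle problems in dimensions two and three. The proofs are by compactness and need no monotonicity formula for the nonlinear equation.
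\end{abstract}

\begin{keyword}
Obstacle problem \sep Singular set \sep Generic regularity \sep Pointwise regularity \sep Fully nonlinear elliptic equation

\MSC[2020] 35R35 \sep 35B65 \sep 35J60 \sep 35J93
\end{keyword}

\end{frontmatter}

\section{Introduction}\label{S1}

The free boundary in the obstacle problem has been a central subject since the work of Caffarelli \cite{C77} (see \cite{PSU} for an account). It is smooth away from the singular set, but this set can be large \cite{Sch77}. Schaeffer \cite{Sch74} conjectured that it is empty for generic data. Singular points have been approached by two methods. The first uses monotonicity formulas (e.g. \cite{C98,CSV,FS,We}). For the Laplacian, it led to the proof of the conjecture by Monneau \cite{Mo} for $n=2$ and by Figalli, Ros-Oton and Serra \cite{FRS} for $n=3,4$. It also led to the theorem of Franceschini and Zato\'n \cite{FZ} that, up to a set of dimension $n-2$, the singular set lies locally on a $C^\infty$ hypersurface. For quasilinear variational problems, this method gives a $C^1$ stratification \cite{FGS}. The second method is linearization. With it, Savin and Yu \cite{SY} treated convex fully nonlinear operators and proved that the top stratum of the singular set lies locally on a $C^{1,\alpha}$ hypersurface. As far as we know, this is the best result for such operators; the recent papers \cite{CL,Za} concern global solutions and the Alt--Phillips problem. For nonlinear equations, the higher regularity of the singular set and Schaeffer's conjecture in $\R^3$ have remained open.

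In this paper, we settle both questions. The operator may depend on the gradient and on the position, so that general smooth obstacles and minimal surfaces are included.

Our starting point is the method of Lian and Zhang \cite{LZ} for boundary pointwise regularity. They compare the solution with the solution of a flat problem by compactness, and their boundary need not be a graph. Their key observation is that one derivative is gained where the gradient vanishes: at such a point, a $C^{1,\alpha}$ boundary is enough for a $C^{2,\alpha}$ expansion \cite[Theorem 4.2]{LZ}. In \cite{LZ2}, they applied this gain to regular free boundaries. We apply it at singular points, where the contact set is not a graph but the solution and its gradient still vanish on it. We approximate the solution by the square of a polynomial $A$. A correction of degree $k$ to the hypersurface $\{A=0\}$ then removes an error of degree $k+1$ from the solution, and this can be repeated to any order (see Lemma \ref{l-exc}).

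The difficulty is that the contact set may have holes. Hence the flat problem is the thin obstacle problem instead of the Dirichlet problem, and the gain can fail. We prove an alternative at each scale: either the approximation improves by an arbitrarily high power, or the singular points are close to a set of dimension at most $n-2$ (see Lemma \ref{l-alt}). A weighted covering argument combines the two cases. The thin obstacle problem was found as the linearized problem in \cite{FS,SY}, and squares of polynomials were used in \cite{FRS,FZ}. An alternative between decay and a small singular set goes back to Simon \cite{Si}. Balancing the size of the singular set against the separation of solutions is the strategy of \cite{FRS}; for minimal hypersurfaces it is carried out scale by scale in \cite{CMSW}.

We refer to Notation \ref{notation} for the symbols. Let $n\geq2$. We consider $u\in C^{1,1}_{loc}(B_1)$ with
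\begin{equation}\label{e-main}
u\geq0\ \text{ in }B_1,\qquad F(D^2u,Du,x)=0\ \text{ a.e. in }\{u>0\}.
\end{equation}
Throughout, $F=F(M,\xi,x)$ is $C^\infty$. It is uniformly elliptic in $M$, locally uniformly in $(\xi,x)$, and it is convex or concave in $M$. We also assume the usual nondegeneracy condition
\begin{equation}\label{e-nondeg}
F(0,0,x)<0.
\end{equation}
The first model is the fully nonlinear obstacle problem
\begin{equation}\label{e-m1}
G(D^2u)=\chi_{\{u>0\}},\qquad u\geq0,
\end{equation}
where $G$ is smooth, convex and uniformly elliptic, and $G(0)=0$. The second is the minimal graph $u+\varphi$ above an obstacle $\varphi\in C^\infty(\bar B_1)$:
\begin{equation}\label{e-m2}
\mathcal M(u+\varphi)=0\ \text{ in }\{u>0\},\qquad u\geq0,
\end{equation}
where $\mathcal M w=\operatorname{div}\big(Dw/\sqrt{1+|Dw|^2}\big)$ and $\mathcal M\varphi<0$.

\begin{definition}\label{d-sing}
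The singular set $\Sigma(u)$ consists of the points $x_0$ with $u(x_0)=0$ and
\begin{equation}\label{e-dens}
\lim_{r\to0}r^{-n}\big|\{u=0\}\cap B_r(x_0)\big|=0.
\end{equation}
We write $x_0\in\Sigma^\infty(u)$ if, in addition, for every $k$ there is a polynomial $A$ such that
\[
u(x)=A(x)^2+O(|x-x_0|^k)\quad\text{as }x\to x_0.
\]
\end{definition}

\begin{remark}\label{r-reg}
For \eqref{e-m1} and \eqref{e-m2}, $\Sigma(u)$ is the usual singular set. Near every point of $\partial\{u>0\}\setminus\Sigma(u)$, the free boundary is a $C^\infty$ hypersurface. See \cite{Lee,SY} for \eqref{e-m1}, \cite{C77,FGS} for \eqref{e-m2}, and \cite{KN,LZ2} for the higher regularity.
\end{remark}

\begin{definition}\label{d-fam}
Let $u^t$ be solutions of \eqref{e-main}, where $t$ ranges over an open interval. Suppose that they are bounded in $C^{1,1}_{loc}(B_1)$, locally uniformly in $t$. We call them an increasing family if $u^t\leq u^{t'}$ for $t<t'$ and
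\begin{equation}\label{e-strict}
\liminf_{t'\downarrow t}\frac{u^{t'}(x)-u^t(x)}{t'-t}>0\quad\text{whenever }u^t(x)>0.
\end{equation}
\end{definition}

Our first result is the pointwise $C^\infty$ regularity at singular points.

\begin{theorem}\label{t-1}
Let $u$ solve \eqref{e-main}. Then
\[
\dim\big(\Sigma(u)\setminus\Sigma^\infty(u)\big)\leq n-2,
\]
and $\Sigma^\infty(u)$ is contained in countably many $C^\infty$ hypersurfaces. If the limit \eqref{e-dens} is locally uniform on $\Sigma(u)$, then near each of its points $\Sigma^\infty(u)$ is contained in a single $C^\infty$ hypersurface.
\end{theorem}

\begin{remark}
The bound $n-2$ is optimal for every $G$, since \eqref{e-m1} has a solution $c(x_1^2+x_2^2)$. For \eqref{e-m1}, the limit \eqref{e-dens} is locally uniform (see \cite{SY}).
\end{remark}

The second result is the generic regularity.

\begin{theorem}\label{t-2}
Let $u^t$ be an increasing family of solutions of \eqref{e-main}.
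\begin{enumerate}
\item[(i)] If $n\leq3$, then $\dim\{t:\Sigma(u^t)\neq\emptyset\}\leq(n-2)/2$.
\item[(ii)] If $n\geq4$, then $\dim\Sigma(u^t)\leq n-4$ for a.e. $t$.
\end{enumerate}
\end{theorem}

It gives Schaeffer's conjecture for the two models in the following form.

\begin{corollary}\label{c-1}
Let $n\leq3$ and $0\leq g\in C^\infty(\partial B_1)$. For $t>0$, let $u^t$ be the solution of \eqref{e-m1}, or of \eqref{e-m2}, with $u^t=g+t$ on $\partial B_1$. Then, for every $t$ outside a set of dimension at most $(n-2)/2$, the free boundary of $u^t$ is a (possibly empty) $C^\infty$ hypersurface. In particular, this holds for a.e. $t$.
\end{corollary}

\begin{remark}
For the Laplacian, \cite{FRS} also proves the endpoint statement $\mathcal H^{n-4}(\Sigma(u^t))=0$ for a.e. $t$. We do not reach this endpoint. For $n=4$, we obtain that the generic singular set has dimension zero, but not that it is empty.
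\end{remark}

Section \ref{S2} treats the thin obstacle problem and proves the compactness and the closedness. Theorem \ref{t-1} is proved in Section \ref{S3}, and Theorem \ref{t-2} and Corollary \ref{c-1} in Section \ref{S4}.

\begin{notation}\label{notation}\leavevmode
\begin{enumerate}
\item $B_r(x)$ is the open ball, and $B_r=B_r(0)$.
\item $|X|$, $\mathcal H^d(X)$ and $\dim X$ are the Lebesgue measure, the Hausdorff measure and the Hausdorff dimension of a set $X$.
\item $\|f\|_X=\sup_X|f|$.
\item $u_{x,r}(y)=r^{-2}u(x+ry)$.
\item $F_{x,r}[w](y)=F\big(D^2w(y),rDw(y),x+ry\big)$.
\item For $S\subset\R^n\times\R$, $\pi(S)$ and $T(S)$ are its projections to $\R^n$ and to $\R$.
\end{enumerate}
\end{notation}

\section{Preliminaries}\label{S2}

We begin with the flat problem. Let $H=\{x_n=0\}$, and let $U$ be a convex open set which is symmetric with respect to $H$. A function $v\in C(U)$ solves the thin obstacle problem if
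\begin{equation}\label{e-thin}
v\geq0\ \text{ on }H\cap U,\qquad\Delta v\leq0\ \text{ in }U,\qquad\Delta v=0\ \text{ in }U\setminus(H\cap\{v=0\}).
\end{equation}
We always denote by $V$ the even part of $v$ with respect to $H$. By reflection, $v-V$ is harmonic in $U$. Hence $V$ also solves \eqref{e-thin}. The next lemma is taken from \cite{ACS} and \cite[Chapter 9]{PSU}.

\begin{lemma}\label{l-known}
Let $V\not\equiv0$ be an even solution of \eqref{e-thin} and $y\in H\cap U$.
\begin{enumerate}
\item[(i)] $V$ is locally $C^{1,1/2}$ in $U\cap\{x_n\geq0\}$, with estimates in terms of its $L^2$ norm.
\item[(ii)] The frequency
\[
N(r,y,V)=\frac{r\int_{B_r(y)}|DV|^2}{\int_{\partial B_r(y)}V^2}
=\frac r2\,\frac{d}{dr}\log\Big(r^{1-n}\int_{\partial B_r(y)}V^2\Big)
\]
is nondecreasing in $r$. If it equals a constant $\lambda$, then $V$ is homogeneous of degree $\lambda$ about $y$.
\item[(iii)] If $V(y)=0$, then $N(0^+,y,V)$ is the degree of a nonzero homogeneous even solution in $\R^n$. No such degree lies in $(3/2,2)$, and the solutions of degree $2$ are harmonic polynomials.
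\end{enumerate}
\end{lemma}

In particular, for $\mu>0$ we have $V=O(|x-y|^\mu)$ if and only if $N(0^+,y,V)\geq\mu$, and then
\begin{equation}\label{e-order}
\|V\|_{B_\rho(y)}\leq C(n,\mu)(\rho/r)^\mu\|V\|_{B_r(y)}\quad\text{if }\rho\leq r\text{ and }B_r(y)\subset U.
\end{equation}
We also use the Hopf lemma in the following form:
\begin{equation}\label{e-hopf}
\begin{gathered}
\text{if $V\leq V'$ are even solutions and $V'-V=o(|x-y|)$}\\
\text{at some $y\in H\cap U$, then $V\equiv V'$.}
\end{gathered}
\end{equation}

The following gaps are due to Franceschini and Savin \cite{FrS}. We include the short proof.

\begin{lemma}\label{l-gap}
Let $m\geq1$ be an integer. An even solution $V$ in $\R^n$ which is homogeneous of degree $\lambda\in(2m,2m+1)$ is zero.
\end{lemma}

\begin{proof}
The function $\psi=\operatorname{Re}(x_n+ix_1)^\lambda$ is harmonic in $\{x_n>0\}$ and $C^1$ up to $H$. Apply Green's identity to $V$ and $\psi$ in $B_1\cap\{x_n>0\}$. The terms on the sphere cancel by homogeneity, so
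\[
\lambda\sin\frac{\lambda\pi}2\int_{H\cap B_1}|x_1|^{\lambda-1}V+\cos\frac{\lambda\pi}2\int_{H\cap B_1}|x_1|^\lambda(-\partial_nV)=0.
\]
Both integrands are nonnegative, and the two coefficients are nonzero and have the same sign. Hence $V=\partial_nV=0$ on $H$, and $V\equiv0$.
\end{proof}

Next, we consider ordered families of solutions. The dimension reduction below follows ideas of \cite{FRS,FT}.

\begin{lemma}\label{l-family}
Let $Z$ be a nonempty compact subset of $(H\cap U)\times C(U)$, where $C(U)$ carries the topology of locally uniform convergence. Suppose that for each $(y,v)\in Z$, $v$ solves \eqref{e-thin} and $V=O(|x-y|^2)$. Suppose also that any two of these functions $v$ are ordered.

Then $Z=\{(y,v_y):y\in Y\}$, where $Y$ is compact and $y\mapsto v_y$ is continuous. Either all $v_y$ equal one odd function, or no $V_y$ is zero and the following hold.
\begin{enumerate}
\item[(i)] There is $C$, depending on $Z$, such that for small $\rho$ and $y,y'\in Y$ with $|y-y'|\leq\rho$,
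\[
\|v_{y'}-v_y\|_{B_\rho(y)}\leq C\|V_y\|_{B_{3\rho}(y)}.
\]
\item[(ii)] $\dim Y\leq n-2$.
\item[(iii)] Let $N(0^+,y,V_y)=2$ and $\tau>0$. There is $s_0>0$ such that for $y'\in Y\cap B_{s_0}(y)$ and $s\leq s_0$, the set $H\cap\{v_{y'}=0\}\cap B_s(y')$ lies within distance $\tau s$ of an $(n-2)$-plane through $y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v\leq v'$, then
\begin{equation}\label{e-even}
0\leq v'-v\leq2(V'-V).
\end{equation}
By \eqref{e-hopf}, $y$ therefore determines $v$. The continuity follows from the compactness of $Z$. If one $V_y$ is zero, then every $V_{y'}$ has a sign and vanishes by \eqref{e-hopf}. Then all $v_y$ coincide by \eqref{e-even}.

Assume now that no $V_y$ is zero, and write $N(r,y)=N(r,y,V_y)$. By compactness, there are $r_0$ and $N_0$ such that $2\leq N(r,y)\leq N_0$ for $y\in Y$ and $r\leq r_0$. Thus the functions $V_y$ satisfy a uniform doubling inequality about $y$.

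(i) The functions $V_y(y+r\,\cdot)/\|V_y\|_{B_r(y)}$, $r\leq r_0/2$, are precompact in $C(\bar B_1)$. Each limit is a nonzero solution and is $O(|x|^2)$ by \eqref{e-order}. By \eqref{e-hopf}, it changes sign in $B_1$. Hence both $\sup_{B_r(y)}V_y$ and $\sup_{B_r(y)}(-V_y)$ are at least $c\|V_y\|_{B_r(y)}$. Since $V_y$ and $V_{y'}$ are ordered, we get
\begin{equation}\label{e-comp}
\|V_{y'}\|_{B_{2\rho}(y')}\leq C\|V_y\|_{B_{3\rho}(y)}\quad\text{if }|y-y'|\leq\rho\leq r_0/4.
\end{equation}
With \eqref{e-even}, this proves (i).

(ii) For every positive integer $i$, the set $Y$ is the countable union of the sets
\[
Y_{i,l,m}=\{y\in Y:\ l/i\leq N(0^+,y)\leq N(1/m,y)<(l+1)/i\},
\]
where $l$ and $m\geq1/r_0$ are integers. Fix $\tau>0$. We claim that if $i$ is large, then for all $l,m$, all $y\in Y_{i,l,m}$ and all $r\leq1/(im)$, the set $Y_{i,l,m}\cap B_r(y)$ lies within distance $\tau r$ of an $(n-2)$-plane through $y$.

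Suppose not. Then along a sequence $i\to\infty$ there are radii $r_i$ as above and points $y_i^0,\dots,y_i^{n-1}$ in one of these sets, such that $(y_i^k-y_i^0)/r_i\to e^k\in H\cap\bar B_1$ and $e^1,\dots,e^{n-1}$ are linearly independent. By \eqref{e-comp}, doubling and Lemma \ref{l-known}, along a subsequence
\[
\frac{V_{y_i^k}(y_i^0+r_ix)}{\|V_{y_i^0}\|_{B_{r_i}(y_i^0)}}\longrightarrow q_k(x-e^k)\quad\text{locally uniformly in }\R^n.
\]
Here the $q_k$ are nonzero even solutions, homogeneous of one degree $\lambda\geq2$. The functions $q_k(\cdot-e^k)$ and $q_0$ are ordered. By homogeneity, $q_k(\cdot-se^k)-q_0$ has one sign for all $s>0$. Letting $s\to0$ and using \eqref{e-hopf}, we get $q_k=q_0$. It follows that $e^k\cdot Dq_0$ has a sign. If $\lambda>2$, this derivative vanishes by the Hopf lemma at the origin. If $\lambda=2$, it is a linear function on $\R^n$ and vanishes as well. Thus $q_0$ depends only on $x_n$, which is impossible for $\lambda\geq2$. The claim follows.

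By the claim, $Y_{i,l,m}\cap B_r(y)$ is covered by $C(n)\tau^{2-n}$ balls of radius $\tau r$ centered in $Y_{i,l,m}$. Iteration gives $\dim Y\leq n-2+C(n)/|\log\tau|$, and we let $\tau\to0$.

(iii) Let $y_i\to y$ in $Y$ and $s_i\to0$. For any $R>0$ and small $r$,
\[
2\leq N(Rs_i,y_i)\leq N(r,y_i)\to N(r,y)
\]
for large $i$. Hence $N(Rs_i,y_i)\to2$. So a subsequence of the normalized functions $V_{y_i}(y_i+s_i\,\cdot)$ converges to a nonzero even harmonic polynomial, homogeneous of degree $2$. Its restriction to $H$ is a nonzero nonnegative quadratic form, whose zero set is a subspace of dimension at most $n-2$. This gives (iii) by contradiction.
\end{proof}

We return to \eqref{e-main}. Our theorems are local. After a rescaling, we may therefore assume that the hypotheses on $F$ hold for $x\in\bar B_1$, and that $u^t$, $0<t<1$, is a nondecreasing family of solutions which is bounded in $C^{1,1}(B_1)$. A single solution is regarded as a constant family; \eqref{e-strict} is used only in Section \ref{S4}. Since $Du^t$ and $D^2u^t$ vanish a.e. on $\{u^t=0\}$, we have $F(D^2u^t,Du^t,x)\leq0$ a.e. in $B_1$. Set
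\[
\bS=\{z=(x,t):\ x\in\Sigma(u^t)\cap B_{1/2}\}.
\]
Fix an integer $K\geq2$. A constant is called universal if it depends only on $n$, $F$, $K$ and the $C^{1,1}$ bound.

\begin{definition}
Let $z=(x,t)\in\bS$ and $0<\eta<1/2$. We say that $z$ is $\eta$-singular at scale $r$ if $r\leq\eta^2$ and
\[
|\{u^t=0\}\cap B_s(x)|\leq\eta s^n\quad\text{for all }s\leq r/\eta.
\]
We say that $z$ is $\eta$-thin at scale $r$ if $\{u^t=0\}\cap B_r(x)$ lies within distance $\eta r$ of an $(n-2)$-plane through $x$.
\end{definition}

Every $z\in\bS$ is $\eta$-singular at some scale, and then at all smaller scales.

\begin{lemma}\label{l-blow}
Let $(x_j,t_j)$ be $\eta_j$-singular at scale $r_j$, where $\eta_j\to0$ and $x_j\to x_0$. Along a subsequence, $u^{t_j}_{x_j,r_j}$ converges locally uniformly in $\R^n$ to a nonzero quadratic form $p\geq0$ with $F(D^2p,0,x_0)=0$. Moreover, if $t_j'\geq t_j$, a subsequence of $D^2u^{t_j'}_{x_j,r_j}$ converges locally in measure to a constant matrix.
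\end{lemma}

\begin{proof}
Let $f_j$ be $u^{t_j'}_{x_j,r_j}$ minus its tangent plane at $0$. We may assume that $f_j\to f$ locally uniformly and $Du^{t_j'}(x_j)\to\xi$. Since $\{u^{t_j'}=0\}\subset\{u^{t_j}=0\}$, we have $F(D^2f_j,\xi,x_0)\to0$ in $L^n_{loc}(\R^n)$. By the stability of viscosity solutions \cite[Theorem 3.8]{CCKS}, $F(D^2f,\xi,x_0)=0$ in $\R^n$. As $|f|\leq C|x|^2$, the Evans--Krylov estimate \cite[Theorem 6.6]{CC} on large balls shows that $f$ is a quadratic form.

The function $f_j-f$ solves a linear uniformly elliptic equation whose right-hand side tends to $0$ in $L^n_{loc}$. By the $W^{2,\delta}$ estimate \cite{Lin}, $D^2f_j\to D^2f$ locally in measure. If $t_j'=t_j$, the tangent plane is zero, so $f\geq0$ and $\xi=0$. Finally, $f\neq0$ by \eqref{e-nondeg}.
\end{proof}

Now we define the quantity to be iterated.

\begin{definition}\label{d-cell}
A cell is a triple $Q=(S,x,r)$ with $S\subset\bS$, $x\in\pi(S)$, $0<r\leq1/4$ and $\pi(S)\subset\bar B_{r/4}(x)$. It is an $\eta$-cell if every $z\in S$ is $\eta$-singular at scale $r$. A cell $(S',x',r')$ is a subcell of $Q$ if $S'\subset S$ and $B_{r'}(x')\subset B_r(x)$.

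A polynomial $A$ of degree at most $K+1$ is $\ep$-admissible for $Q$ if $\ep\geq r^K$ and, in $B_1$,
\begin{equation}\label{e-adm}
\begin{gathered}
|D^iA|\leq\ep^{(i-1)/K}\quad(2\leq i\leq K+1),\qquad|F_{x,r}[A^2]|\leq\ep,\\
|u^t_{x,r}-A^2|\leq\ep\quad\text{for all }t\in T(S).
\end{gathered}
\end{equation}
The excess $E(Q)$ is the infimum of the $\ep$ for which such an $A$ exists. For $z=(x,t)$, we write $E(z,r)=E(\{z\},x,r)$.
\end{definition}

We record some simple facts. Taking $A=0$ shows that $E(Q)\leq C$. Replacing $A$ by $A(y+\rho\,\cdot)/\rho$ shows that
\begin{equation}\label{e-restr}
E(Q')\leq\rho^{-2}E(Q)\quad\text{for every subcell $Q'$ of radius $\rho r$}.
\end{equation}
If $A$ is $\ep$-admissible and $\ep\leq1$, then $A$ is bounded and $D^2(A^2)=2DA\otimes DA+O(\ep^{1/K})$. By \eqref{e-nondeg}, there are universal $c,C>0$ such that
\begin{equation}\label{e-grad}
c\leq|DA|\leq C\ \text{ in }B_1\quad\text{if }\ep\leq c.
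\end{equation}
Lastly, for polynomials of bounded degree, the norm of a product on a ball $B$ is comparable to the product of the norms. Hence
\begin{equation}\label{e-prod}
\|A\|_B\,\min_\pm\|A\pm A'\|_B\leq C\|A^2-(A')^2\|_B.
\end{equation}

The next lemma gives the compactness and the closedness. As in \cite[Lemma 2.7]{LZ}, the equicontinuity holds up to an error which disappears in the limit.

\begin{lemma}\label{l-lin}
Let $Q_j=(S_j,x_j,r_j)$ be cells with $\ep_j=2E(Q_j)\to0$. Write $F_j=F_{x_j,r_j}$ and $u_j^t=u^t_{x_j,r_j}$. Along a subsequence, there are polynomials $A_j$ of degree at most $K+1$, converging to a nonzero linear form $\ell$, such that in $B_1$
\[
|D^iA_j|\leq C\ep_j^{(i-1)/K}\quad(i\geq2),\qquad F_j[A_j^2]=o(\ep_j),
\]
and
\[
v_j^t:=\frac{u_j^t-A_j^2}{\ep_j}\quad\text{satisfies}\quad|v_j^t|\leq C\quad(t\in T(S_j)),
\]
where $C$ is universal. Let $x_0=\lim x_j$, $H=\{\ell=0\}$ and
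\[
L=\sum_{a,b}\frac{\partial F}{\partial M_{ab}}\big(D^2(\ell^2),0,x_0\big)\,\partial_{ab}.
\]
For any $t_j\in T(S_j)$, the sequence $v_j^{t_j}$ is precompact in $C(B_1)$. Every limit $v$ satisfies
\begin{equation}\label{e-limit}
v\geq0\ \text{ on }H\cap B_1,\quad Lv\leq0\ \text{ in }B_1,\quad Lv=0\ \text{ in }B_1\setminus(H\cap\{v=0\}).
\end{equation}
Along the corresponding subsequence, the sets $\{u_j^{t_j}=0\}$ accumulate in $B_1$ only on $H\cap\{v=0\}$.
\end{lemma}

\begin{proof}
First, we choose $A_j$. Let $\tilde A_j$ be $\ep_j$-admissible. By \eqref{e-adm} and \eqref{e-grad}, a subsequence converges to a nonconstant affine function $\ell$. Since $x_j\in\pi(S_j)$, we have $\ell(0)=0$. Note that $r_j\to0$. Hence, for polynomials $P_j\to\ell^2$ and $R_j\to R$ of bounded degree,
\begin{equation}\label{e-diff}
\ep_j^{-1}\big(F_j[P_j+\ep_jR_j]-F_j[P_j]\big)\to LR\quad\text{uniformly in }B_1.
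\end{equation}

Put $\kappa_j=\ep_j^{1/K}\geq r_j$. By \eqref{e-adm}, the derivatives of order $i\geq1$ of $D^2(\tilde A_j^2)$, of $r_jD(\tilde A_j^2)$ and of $x_j+r_jy$ are $O(\kappa_j^i)$. By the chain rule,
\[
D^{K+1}F_j[\tilde A_j^2]=O(\kappa_j^{K+1})=o(\ep_j).
\]
So a subsequence of $F_j[\tilde A_j^2]/\ep_j$ converges uniformly to a polynomial $\phi$ of degree at most $K$, with $|\phi|\leq1$ in $B_1$. The map
\begin{equation}\label{e-map}
q\longmapsto L(\ell^2q)
\end{equation}
on the polynomials of degree at most $K$ is injective, by uniqueness for the Cauchy problem. Hence it is bijective. Its inverse is universally bounded, because $(L,\ell)$ ranges over a compact set. Solve $2L(\ell^2q)=-\phi$ and set $A_j=\tilde A_j+\ep_j\ell q$. By \eqref{e-diff}, $A_j$ has the stated properties.

Next, we prove the compactness. Write $u_j=u_j^{t_j}$ and $v_j=v_j^{t_j}$. There are linear operators $L_j$ with measurable coefficients, uniformly elliptic and with drift $O(r_j)$, such that a.e.
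\[
L_jv_j\leq o(1)\ \text{ in }B_1,\qquad L_jv_j=o(1)\ \text{ in }\{u_j>0\}.
\]
Fix $R<1$; the following constants depend on $R$. We have $v_j\geq0$ on the hypersurface $\{A_j=0\}$, which converges smoothly to $H$. The exterior ball barrier, applied on each side of it, gives
\begin{equation}\label{e-lower}
v_j\geq-C|A_j|\quad\text{in }B_{(1+R)/2}.
\end{equation}
Let $y\in B_R$ and $u_j(y)=0$. Then $v_j(y)=-A_j(y)^2/\ep_j$, and \eqref{e-lower} implies
\begin{equation}\label{e-contact}
|A_j(y)|\leq C\ep_j,\qquad-C\ep_j\leq v_j(y)\leq0.
\end{equation}
For $s\leq(1-R)/8$, the function $v_j+C(s+\ep_j)$ is therefore a nonnegative supersolution in $B_{4s}(y)$, and it is at most $C(s+\ep_j)$ at $y$. Moreover, $v_j^+$ is a subsolution, since $\{v_j>0\}\subset\{u_j>0\}$. In both cases the right-hand side is $o(1)$. The weak Harnack inequality and the local maximum principle \cite[Theorems 9.22 and 9.20]{GT} give
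\[
\|v_j\|_{B_s(y)}\leq C(s+\ep_j).
\]
This controls the oscillation of $v_j$ near $\{u_j=0\}$. Away from this set, the interior H\"older estimate applies. Thus $v_j$ is equicontinuous up to an error $O(\ep_j)$, and the precompactness follows.

Finally, let $v_j\to v$. By \eqref{e-lower}, $v\geq0$ on $H$. The last assertion of the lemma follows from \eqref{e-contact}. Suppose that a quadratic polynomial $\psi$ touches $v$ strictly from below. Then $A_j^2+\ep_j\psi$ plus a constant touches $u_j$ from below at a nearby point. A $C^{1,1}$ strong supersolution is a viscosity supersolution (see \cite{CCKS}), so $F_j[A_j^2+\ep_j\psi]\leq0$ there. By \eqref{e-diff}, $L\psi\leq0$. Near a point outside $H\cap\{v=0\}$, we have $u_j>0$ for large $j$, and the same argument applies from above. This proves \eqref{e-limit}.
\end{proof}

\begin{remark}
A linear map with universally bounded norm and inverse turns $L$ into $\Delta$ and $H$ into $\{x_n=0\}$. For a solution of \eqref{e-limit}, ``even'' and ``odd'' refer to the corresponding reflection, and $U$ is the intersection of $B_1$ with its reflected image. It contains $B_c(y)$ for all $y\in H\cap B_{1/2}$, with $c$ universal. The results on \eqref{e-thin} then apply, with the radii changed by bounded factors.
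\end{remark}

The following lemma contains the gain of one derivative. The odd part of the limit is absorbed by moving $\{A_j=0\}$, so that the excess at smaller scales is measured by the even part.

\begin{lemma}\label{l-exc}
In the setting of Lemma \ref{l-lin}, there are universal $c,C>0$ such that the following hold for $0<\rho\leq c$.
\begin{enumerate}
\item[(i)] Let $v$ be one of the limits and $y\in H\cap\bar B_{1/4}$. Let $Q_j'=(S_j',x_j+r_jy_j,\rho r_j)$ be subcells with $|y_j-y|\leq\rho$, and put
\[
\omega=\limsup_j\sup_{t\in T(S_j')}\|v_j^t-v\|_{B_{2\rho}(y)}.
\]
Then
\[
\limsup_j\frac{E(Q_j')}{\ep_j}\leq C\rho^K+\rho^{-2}\big(\|V\|_{B_{2\rho}(y)}+\omega\big).
\]
\item[(ii)] Let $z_j=(x_j+r_jy_j,t_j)\in S_j$, $y_j\to y$ and $v_j^{t_j}\to v$. Then $y\in H$ and
\[
\|V\|_{B_{c\rho}(y)}\leq C\rho^2\limsup_j\frac{E(z_j,\rho r_j)}{\ep_j}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
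(i) The Taylor polynomial of degree $K+1$ of $v-V$ at $y$ is odd and is annihilated by $L$. Hence it equals $2\ell q$, where $q$ has degree at most $K$ and universally bounded coefficients. We have $|v-V-2\ell q|\leq C\rho^{K+2}$ in $B_{2\rho}(y)$. Moreover,
\[
(A_j+\ep_jq)^2=A_j^2+2\ep_j\ell q+o(\ep_j),\qquad F_j[(A_j+\ep_jq)^2]=o(\ep_j)
\]
by \eqref{e-diff}. Let $A_j'=(A_j+\ep_jq)(y_j+\rho\,\cdot)/\rho$. Then $|D^iA_j'|\leq(C\rho^K\ep_j)^{(i-1)/K}$ for $i\geq2$, and $(\rho r_j)^K\leq\rho^K\ep_j$. Testing \eqref{e-adm} for $Q_j'$ with $A_j'$ gives (i).

(ii) Lemma \ref{l-lin} gives $y\in H$. Let $\ep_j'=2E(z_j,\rho r_j)$. By \eqref{e-restr}, we may assume that $\ep_j'/\ep_j\to e<\infty$. Scaling back an $\ep_j'$-admissible polynomial, we obtain $A_j'$ with
\[
|u_j^{t_j}-(A_j')^2|\leq\rho^2\ep_j',\qquad|F_j[(A_j')^2]|\leq\ep_j'\quad\text{in }B_\rho(y_j).
\]
By \eqref{e-prod}, after a change of sign, $(A_j'-A_j)/\ep_j$ is bounded. So a subsequence of $((A_j')^2-A_j^2)/\ep_j$ converges to a polynomial $R$ of degree at most $K+2$ which is divisible by $\ell$. By \eqref{e-diff},
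\[
|v-R|\leq\rho^2e,\qquad|LR|\leq e\quad\text{in }B_\rho(y).
\]
The same inequalities hold for the even parts in $B_{c\rho}(y)$. The even part of $R$ is divisible by $\ell^2$. By the rescaled bound for the inverse of \eqref{e-map}, it is bounded by $C\rho^2e$ in $B_{c\rho}(y)$. This proves (ii).
\end{proof}

\section{Pointwise $C^\infty$ regularity at singular points}\label{S3}

In this section, we prove Theorem \ref{t-1}. The first lemma replaces the frequency formula for the nonlinear equation.

\begin{lemma}\label{l-mono}
Let $\mu=7/4$, or $\mu=2m+1/2$ with an integer $m\geq1$, and suppose that $K\geq\mu$. There are universal $\eta$ and $C$ with the following property. If $z$ is $\eta$-singular at scale $r$ and $\sup_{s\leq r}s^{2-\mu}E(z,s)<\infty$, then
\[
E(z,s)\leq C(s/r)^{\mu-2}E(z,r)\quad\text{for all }s\leq r.
\]
For $\mu=7/4$, the supremum is always finite.
\end{lemma}

\begin{proof}
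The last statement holds because $E\leq C$. Let $\Phi(s)=s^{2-\mu}E(z,s)$ and choose $s_*\leq r$ with $2\Phi(s_*)\geq\sup_{(0,r]}\Phi$. Let $\rho$ be a small universal constant, to be fixed below. By \eqref{e-restr}, it is enough to show that $s_*>\rho r$ if $\eta$ is small.

Suppose not, and consider the scale $s_*/\rho$. We obtain points $z_j$ which are $\eta_j$-singular at scales $r_j$, with $\eta_j\to0$, such that
\begin{equation}\label{e-pick}
E(z_j,\theta r_j)\leq2(\theta/\rho)^{\mu-2}E(z_j,\rho r_j)\quad\text{for all }0<\theta\leq1.
\end{equation}
Along a subsequence, $E(z_j,r_j)\to e$. By Lemma \ref{l-blow}, for fixed $\theta$ the rescalings at the scales $r_j$ and $\theta r_j$ converge to the same quadratic form. So a polynomial which is admissible at one of these scales is admissible at the other, up to an error $o(1)$. Thus $E(z_j,\theta r_j)\to e$ as well. If $e>0$, then \eqref{e-pick} gives $1\leq2(\theta/\rho)^{\mu-2}$. This fails for small $\theta$ if $\mu>2$, and for $\theta=1$ if $\mu=7/4$ and $\rho<1/16$. Hence $e=0$.

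Apply Lemma \ref{l-lin} with $S_j=\{z_j\}$, and let $v$ be a limit. By \eqref{e-pick}, \eqref{e-restr} and Lemma \ref{l-exc}(ii), $V=O(|x|^\mu)$. By Lemmas \ref{l-known} and \ref{l-gap}, either $V\equiv0$ or $N(0^+,0,V)\geq\mu+1/4$. Therefore \eqref{e-order} gives $\|V\|_{B_{2\rho}}\leq C\rho^{\mu+1/4}$, where $C$ does not depend on $\rho$. By Lemma \ref{l-exc}(i) and \eqref{e-pick} with $\theta=1$,
\[
\frac12\rho^{\mu-2}\leq\limsup_j\frac{E(z_j,\rho r_j)}{E(z_j,r_j)}\leq C\rho^{\mu-2+1/4}.
\]
This is a contradiction if $\rho$ is small enough.
\end{proof}

The next lemma is the main step. Given cells $Q_j=(S_j,x_j,r_j)$, a point $y$ and $\rho\leq1/2$, set
\[
S_j(y,\rho)=\{(x,t)\in S_j:\ |x-x_j-r_jy|<\rho r_j/8\}.
\]
If this set is nonempty, $Q_j(y,\rho)$ denotes the subcell formed by it, any point of its projection, and the radius $\rho r_j$.

\begin{lemma}\label{l-alt}
Let $Q_j$ be $\eta_j$-cells with $\eta_j\to0$. Along a subsequence, the sets $(\pi(S_j)-x_j)/r_j$ converge in the Hausdorff distance to a compact set $Y$, and
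\[
e(y,\rho)=\limsup_j\frac{E(Q_j(y,\rho))}{E(Q_j)}
\]
satisfies one of the following as $\rho\to0$.
\begin{enumerate}
\item[(I)] $\dim Y\leq n-1$, and $e(y,\rho)=O(\rho^K)$ for each $y\in Y$.
\item[(II)] $\dim Y\leq n-2$, and each $y\in Y$ satisfies (a) or (b):
\begin{enumerate}
\item[(a)] $e(y,\rho)=O(\rho)$;
\item[(b)] $e(y,\rho)=O(1)$, and for every small $\tau>0$ there is $s_0\in(0,1/2)$ such that, if $\rho\leq s_0$ and $j$ is large (depending on $\rho$), every $z\in S_j(y,\rho)$ is $\tau$-thin at all scales in $[\rho r_j,s_0r_j]$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the sets converge, that $x_j\to x_0$, and that $E(Q_j)$ converges.

\emph{Case 1: $\lim E(Q_j)>0$.} Choose $t_j$ with $(x_j,t_j)\in S_j$. By Lemma \ref{l-blow}, we may assume that $u^{t_j}_{x_j,r_j}\to p$. For any other $t_j'\in T(S_j)$, a subsequence of $u^{t_j'}_{x_j,r_j}$ converges to some $p'(\cdot-y')$, where $p'$ is also as in Lemma \ref{l-blow}. The two limits are ordered in $\R^n$. Hence $D^2p-D^2p'$ is semidefinite, and it vanishes by ellipticity. The limits then differ by a constant, which is zero because both have minimum zero. Thus $u^t_{x_j,r_j}\to p$ locally uniformly, and uniformly in $t\in T(S_j)$.

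If $p$ had rank one, say $p=\ell^2$, then $A=\ell$ would show that $E(Q_j)\to0$. So $\{p=0\}$ is a subspace of dimension at most $n-2$. It contains $Y$ and all limit points of the rescaled contact sets. Since $E\leq C$, (II) holds, and every $y$ satisfies (b).

\emph{Case 2: $E(Q_j)\to0$.} Apply Lemma \ref{l-lin} and put
\[
Z_j=\big\{\big((x-x_j)/r_j,\,v_j^t\big):\ (x,t)\in S_j\big\}\subset\bar B_{1/4}\times C(B_1).
\]
This is a separable metrizable space, and any sequence of points $\zeta_j\in Z_j$ is precompact. So a subsequence of $Z_j$ converges in the Hausdorff distance to a compact set $Z$. Every point of $Z$ is a limit along this whole subsequence. Hence any two functions occurring in $Z$ are ordered.

For $z_j\in S_j$ and $\theta\leq1/2$, Lemma \ref{l-mono} with $\mu=7/4$ and \eqref{e-restr} give
\[
E(z_j,\theta r_j)\leq C\theta^{-1/4}E(z_j,r_j/2)\leq C\theta^{-1/4}\ep_j
\]
for large $j$. By Lemma \ref{l-exc}(ii), every $(y,v)\in Z$ has $y\in H$ and $V=O(|x-y|^{7/4})$. By Lemma \ref{l-known}(iii), $V=O(|x-y|^2)$. Therefore Lemma \ref{l-family} applies.

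If all $v_y$ equal one odd function, Lemma \ref{l-exc}(i) gives (I). Otherwise $\dim Y\leq n-2$, and Lemma \ref{l-exc}(i) and Lemma \ref{l-family}(i) give
\[
e(y,\rho)\leq C\rho^K+C\rho^{-2}\|V_y\|_{B_{C\rho}(y)}
\]
for small $\rho$. By Lemma \ref{l-gap}, $N(0^+,y,V_y)$ is either at least $3$ or equal to $2$. In the first case, (a) holds. In the second case, $e(y,\rho)=O(1)$. Moreover, let $z_j\in S_j(y,\rho)$. A subsequence of the corresponding points of $Z_j$ converges to some $(y',v_{y'})$ with $|y'-y|\leq\rho/8$. By Lemma \ref{l-lin}, the rescaled contact sets accumulate only on $H\cap\{v_{y'}=0\}$. The thinness in (b) now follows from Lemma \ref{l-family}(iii), applied with $\tau/4$ in balls of twice the radius.
\end{proof}

We turn this alternative into a covering. We say that the subcells $(S_i,x_i,r_i)$ cover $(S,x,r)$ if $S=\bigcup S_i$.

\begin{lemma}\label{l-cover}
Let $W$ assign a number in $(0,\infty]$ to each cell. Suppose that whenever $Q_j$ and $Y$ satisfy the conclusion of Lemma \ref{l-alt} and $W(Q_j)<\infty$, there is $d>\dim Y$ such that for each $y\in Y$,
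\begin{equation}\label{e-weight}
\limsup_j\frac{W(Q_j(y,\rho))}{W(Q_j)}=O(\rho^d)\quad\text{as }\rho\to0.
\end{equation}
Then there is $\eta>0$ such that every $\eta$-cell $Q$ of radius $r$ with $W(Q)<\infty$ is covered by finitely many subcells $Q^i$, with radii in $[\eta r,r/2]$ and
\[
\sum_iW(Q^i)\leq\frac12W(Q).
\]
\end{lemma}

\begin{proof}
Otherwise, there is a counterexample $Q_j$ for each $\eta=1/j$. Pass to the subsequence of Lemma \ref{l-alt}. For $m\geq2$, let $Y_m$ be the set of $y\in Y$ for which the left-hand side of \eqref{e-weight} is at most $m\rho^d$ for all $\rho\leq1/m$. Then $Y=\bigcup Y_m$ and $\mathcal H^d(Y_m)=0$. Cover $Y_m$ by balls $B_{\rho_i/8}(y_i)$ with
\[
y_i\in Y_m,\qquad\rho_i\leq1/m,\qquad m\sum_i\rho_i^d\leq2^{-m-1}.
\]
Finitely many of all these balls cover $Y$. For large $j$, the corresponding subcells $Q_j(y_i,\rho_i)$ cover $Q_j$, all $\rho_i$ exceed $1/j$, and
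\[
\sum_iW(Q_j(y_i,\rho_i))\leq\Big(\frac14+o(1)\Big)W(Q_j).
\]
This is a contradiction.
\end{proof}

Subcells of $\eta$-cells are $\eta$-cells, so the lemma can be iterated. We obtain finite covers $\mathcal G_m$ of $Q$, called generations, whose cells have radii at most $2^{-m}r$ and satisfy
\begin{equation}\label{e-gen}
\sum_{Q'\in\mathcal G_m}W(Q')\leq2^{-m}W(Q).
\end{equation}

The last lemma passes from the decay of the excess to an expansion.

\begin{lemma}\label{l-camp}
Let $z=(x_0,t)\in\bS$ and let $k\geq2$ be an integer. Suppose that $E(z,r)\leq C_0r^{k-3/2}$ for $r\leq r_0$. Then there is a polynomial $A$ of degree at most $k-1$ such that
\[
\|A\|_{B_1}\leq C,\qquad|u^t(x)-A(x)^2|\leq C|x-x_0|^{k+1/2}\quad\text{in }B_1,
\]
where $C$ depends only on $C_0$, $r_0$, $k$ and universal constants.
\end{lemma}

\begin{proof}
Decrease $r_0$ so that \eqref{e-grad} applies. For $r=2^{-i}r_0$, scale back an admissible polynomial. We obtain $A_r$ with $c\leq|DA_r|\leq C$, $|A_r|\leq Cr$ and $|u^t-A_r^2|\leq Cr^{k+1/2}$ in $B_r(x_0)$. By \eqref{e-prod}, the signs can be chosen successively so that
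\[
\|A_r-A_{r/2}\|_{B_{r/2}(x_0)}\leq Cr^{k-1/2}.
\]
So the coefficients of degree $l$ about $x_0$ differ by at most $Cr^{k-1/2-l}$. For $l\leq k-1$, they converge at this rate, and their limits define $A$. For $l\geq k$, they are bounded by $Cr^{k-1/2-l}$. Hence $|A_r-A|\leq Cr^{k-1/2}$ in $B_r(x_0)$, and the lemma follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t-1}.} We use the constant family $u^t=u$ and identify $z$ with its point $x$.

First, we estimate the exceptional set. Fix an integer $k\geq2$ and $\gamma>0$, and choose $K\geq2$ with $\gamma K\geq1$. Let
\[
W(Q)=r^{n-2+\gamma}E(Q)^\gamma.
\]
Then \eqref{e-weight} holds, with $d=n-1+\gamma$ in case (I) and $d=n-2+\gamma$ in case (II). Let $\eta$ be given by Lemma \ref{l-cover}. The set $\bS$ is a countable union of sets belonging to $\eta$-cells. Fix one such cell and consider its generations.

Call a cell $Q'$ of radius $r'$ bad if $E(Q')>(r')^k$. By \eqref{e-gen},
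\[
\sum_m\ \sum_{Q'\in\mathcal G_m\text{ bad}}(r')^{\,n-2+\gamma(k+1)}<\infty.
\]
Hence the points which lie in infinitely many bad cells form a set of dimension at most $n-2+\gamma(k+1)$. Any other point $x_0$ lies in a descending chain of cells, one from each generation, of which only finitely many are bad. The ratio of consecutive radii is at least $\eta$. By \eqref{e-restr}, $E(x_0,r)=O(r^k)$ as $r\to0$. By Lemma \ref{l-camp}, $u=A^2+O(|x-x_0|^k)$ for some polynomial $A$.

The set of singular points without such an expansion does not depend on $\gamma$ or $K$. Letting $\gamma\to0$ and taking the union over $k$, we obtain $\dim(\Sigma(u)\setminus\Sigma^\infty(u))\leq n-2$.

Next, we show that for $x_0\in\Sigma^\infty(u)$ and every $K$,
\begin{equation}\label{e-infty}
E(x_0,r)=O(r^K)\quad\text{as }r\to0.
\end{equation}
Take $A$ with $u=A^2+O(|x-x_0|^{K+3})$. Since $A(x_0)=0$, we may truncate $A$ to degree $K+1$. By Lemma \ref{l-blow}, $DA(x_0)\neq0$. Let $f=F(D^2(A^2),D(A^2),x)$, and suppose that its first nonzero Taylor term at $x_0$ has degree $i\leq K$. For small $r$, there is then a ball of radius $cr$ in $B_r(x_0)$ on which $A^2\geq cr^2$ and $|f|\geq cr^i$. On this ball $u>0$. So $u-A^2$ solves there a linear uniformly elliptic equation with bounded drift and right-hand side $-f$, which has one sign. Comparison with a paraboloid gives $\|u-A^2\|_{B_r(x_0)}\geq cr^{i+2}$, a contradiction. Hence $f=O(|x-x_0|^{K+1})$, and testing \eqref{e-adm} with $A(x_0+r\,\cdot)/r$ gives \eqref{e-infty}.

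Finally, we make the expansions uniform. Let $\eta$ be given by Lemma \ref{l-mono} for $\mu=5/2$ and $K=3$. Let $X_i$ be the set of points of $\Sigma^\infty(u)\cap B_{1/2}$ which are $\eta$-singular at scale $1/i$. These sets cover $\Sigma^\infty(u)\cap B_{1/2}$. If \eqref{e-dens} is uniform, one of them is enough.

Fix $i$. By \eqref{e-infty} and Lemma \ref{l-mono}, $E(x_0,r)\leq Cr^{1/2}$ uniformly for $x_0\in X_i$. The rescaled contact set lies in $\{A^2\leq\ep\}$ for any $\ep$-admissible $A$. So \eqref{e-grad} gives
\[
|\{u=0\}\cap B_r(x_0)|\leq Cr^{n+1/4}\quad\text{uniformly for }x_0\in X_i.
\]
Thus, for every $\eta'$, all points of $X_i$ are $\eta'$-singular at one common scale. Let $k\geq2$ be even. Apply \eqref{e-infty} and Lemma \ref{l-mono} with $\mu=k+1/2$ and $K=k+1$, and then Lemma \ref{l-camp}. For each $x_0\in X_i$, we obtain a unique polynomial $P^k_{x_0}$ of degree at most $k$ with
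\[
|u(x)-P^k_{x_0}(x)|\leq C(i,k)|x-x_0|^{k+1/2}.
\]
Comparing two of these on a ball of radius comparable to $|x_0-x_1|$ gives
\[
|D^l(P^k_{x_0}-P^k_{x_1})(x_1)|\leq C(i,k)|x_0-x_1|^{k+1/2-l}\quad(x_0,x_1\in X_i,\ l\leq k).
\]
These jets are consistent as $k$ varies and extend to $\bar X_i$. By Whitney's extension theorem \cite{Wh}, they are the jets of a function $\Psi\in C^\infty(\R^n)$. On $X_i$, we have $D\Psi=0$ and $D^2\Psi\neq0$. Given $x_0\in X_i$, choose $e$ with $\partial_{ee}\Psi(x_0)\neq0$. Near $x_0$, the set $\{\partial_e\Psi=0\}$ is a $C^\infty$ hypersurface which contains $X_i$. \qed

\section{Generic regularity}\label{S4}

In this section, $u^t$ is an increasing family. The excess bounds from above the distance between two solutions in one cell. We now bound this distance from below in terms of the parameters.

For a continuous function $w\geq0$ on a closed ball $\bar B$, let
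\[
m(w,B)=\max\big\{a\geq0:\ |\{w\geq a\}\cap B|\geq|B|/4\big\}.
\]
For $z=(x,t)\in\bS$ and a cell $Q$ with set $S$ and radius $r$, define
\[
h(z,r)=\inf_{t<t'<1}\frac{m\big(u^{t'}-u^t,B_{r/2}(x)\big)}{t'-t},\qquad h(Q)=\inf_{z\in S}h(z,r).
\]
By \eqref{e-adm},
\begin{equation}\label{e-time}
h(Q)\diam T(S)\leq2r^2E(Q).
\end{equation}
Moreover, for each $z$ we have
\begin{equation}\label{e-pos}
h(z,r)>0\quad\text{for all small }r.
\end{equation}
Indeed, by \eqref{e-strict} and the monotonicity, the closed sets
\[
\{u^{t'}-u^t\geq(t'-t)/i\ \text{ for all }t'\in(t,1)\}
\]
increase with $i$ to a set containing $\{u^t>0\}$. For small $r$, the latter fills more than half of $B_{r/2}(x)$.

\begin{lemma}\label{l-grow}
There is a universal $c_0\in(0,1)$ with the following property. For every $\theta_0\in(0,1)$ there is $\tau>0$ such that, if $z$ is $\tau$-singular at scale $r$ and $\theta_0\leq\theta\leq1$, then
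\[
h(z,\theta r)\geq c_0\theta\,h(z,r).
\]
If $z$ is also $\tau$-thin at scale $r$, then $h(z,\theta r)\geq c_0h(z,r)$.
\end{lemma}

\begin{proof}
Suppose that one of the inequalities fails along a sequence $\tau_j\to0$, for some $z_j=(x_j,t_j)$, $r_j$ and $\theta_j\to\theta\geq\theta_0$. Then there are $t_j'>t_j$ and positive multiples $w_j$ of $u^{t_j'}_{x_j,r_j}-u^{t_j}_{x_j,r_j}$ such that $m(w_j,B_{1/2})=1$ and
\begin{equation}\label{e-fail}
m(w_j,B_{\theta_j/2})<c_0\theta_j,\quad\text{respectively}\quad m(w_j,B_{\theta_j/2})<c_0.
\end{equation}
Along a subsequence, the sets $\{u^{t_j}_{x_j,r_j}=0\}$ accumulate in $B_1$ only on a linear subspace $\Pi$. In the first case, $\Pi$ is a hyperplane given by Lemma \ref{l-blow}. In the second case, it has dimension $n-2$.

Away from $\Pi$, both solutions are positive for large $j$. So $w_j$ solves there a homogeneous linear uniformly elliptic equation with drift $O(r_j)$. By Lemma \ref{l-blow}, we may assume that its leading coefficients converge in measure to constants.

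Choose $y_j\in B_{1/2}$ with $w_j(y_j)\geq1$ and $\dist(y_j,\Pi)\geq c(n)$. We may assume that $y_j\to y$. Let $\Omega$ be the component of $B_1\setminus\Pi$ containing $y$. By the Harnack inequality and \cite[Theorem 3.8]{CCKS}, a subsequence of $w_j/w_j(y_j)$ converges locally uniformly in $\Omega$. The limit $w$ is a positive solution of an equation with constant coefficients, and $w(y)=1$.

In the first case, the Hopf lemma gives $w\geq c\dist(\cdot,\Pi)$ in the half ball $\Omega\cap B_{3/4}$. In the second case, $\Pi$ is polar. Hence $w$ extends to a supersolution in $B_1$, and $w\geq c$ in $\Omega\cap B_{3/4}$. In both cases $c$ is universal. This contradicts \eqref{e-fail} if $c_0$ is a small universal constant.
\end{proof}

Given $\delta>0$, choose $\theta_0$ with $\theta_0^\delta\leq c_0$, and let $\tau$ be as in the lemma. If $z$ is $\tau$-singular at scale $r$, iteration gives
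\begin{equation}\label{e-g1}
h(z,\rho r)\geq c_0\rho^{1+\delta}h(z,r)\quad\text{for }0<\rho\leq1.
\end{equation}
If $z$ is also $\tau$-thin at all scales in $[\rho r,r]$, then
\begin{equation}\label{e-g2}
h(z,\rho r)\geq c_0\rho^\delta h(z,r).
\end{equation}

\begin{lemma}\label{l-weight}
Let $s>n-2$, $\beta>0$ and $\beta(K-1)\geq1$. Then
\[
W(Q)=r^s\big(E(Q)/h(Q)\big)^\beta
\]
satisfies the hypothesis of Lemma \ref{l-cover}.
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $s-\beta\delta>n-2$. In case (I) of Lemma \ref{l-alt}, \eqref{e-g1} gives \eqref{e-weight} with
\[
d=s+\beta(K-1-\delta)>n-1.
\]
In case (II), take $d=s-\beta\delta$. If $y$ satisfies (a), then \eqref{e-weight} again follows from \eqref{e-g1}. If $y$ satisfies (b), let $s_0$ correspond to the above $\tau$. Apply \eqref{e-g1} between the scales $r_j$ and $s_0r_j$, and \eqref{e-g2} between $s_0r_j$ and $\rho r_j$. For large $j$, we get
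\[
h(Q_j(y,\rho))\geq c_0^2s_0\rho^\delta h(Q_j).
\]
Since $e(y,\rho)=O(1)$, \eqref{e-weight} follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t-2}.} Let $\sigma\geq0$ and $\beta>0$ satisfy $s:=\sigma+2\beta>n-2$. Choose $K$ and $W$ as in Lemma \ref{l-weight}, and $\eta$ as in Lemma \ref{l-cover}. By \eqref{e-pos}, $\bS$ is a countable union of sets $S$ belonging to $\eta$-cells $Q$ with $h(Q)>0$. It is enough to treat one of them. By \eqref{e-time} and \eqref{e-gen},
\begin{equation}\label{e-sum}
\sum_{(S',x',r')\in\mathcal G_m}(r')^\sigma\big(\diam T(S')\big)^\beta\leq2^{\beta-m}W(Q).
\end{equation}

Let $n\leq3$. Take $\sigma=0$ and any $\beta>(n-2)/2$. Letting $m\to\infty$ in \eqref{e-sum} gives $\mathcal H^\beta(T(S))=0$. Hence $\mathcal H^\beta(T(\bS))=0$, which proves (i).

Let $n\geq4$. Take $\beta=1$ and any $\sigma>n-4$. Let $I(S')$ be the smallest closed interval containing $T(S')$, and put
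\[
f_m(t)=\sum_{(S',x',r')\in\mathcal G_m}(r')^\sigma\chi_{I(S')}(t).
\]
By \eqref{e-sum}, $\sum_m\int f_m\,dt<\infty$. Thus $f_m(t)\to0$ for a.e. $t$. The balls $B_{r'}(x')$ with $t\in I(S')$ cover the slice $\{x:(x,t)\in S\}$. So this slice is $\mathcal H^\sigma$-null for a.e. $t$. Taking the countable union over $S$ and a sequence $\sigma\downarrow n-4$, we obtain (ii). \qed

\medskip

\noindent\textbf{Proof of Corollary \ref{c-1}.} The solutions exist, belong to $C(\bar B_1)$, and are bounded in $C^{1,1}_{loc}(B_1)$ locally uniformly in $t$. For \eqref{e-m2}, the same is true of their Lipschitz norms on $\bar B_1$. See \cite{Lee} for \eqref{e-m1} and \cite[Chapter IV]{KS} for \eqref{e-m2}.

Fix $t>0$ and let $t<t'\leq t+1$. By comparison, $w=(u^{t'}-u^t)/(t'-t)$ satisfies $0\leq w\leq1$, and $w=1$ on $\partial B_1$. In $\{u^t>0\}$, it solves a homogeneous linear equation, in nondivergence form for \eqref{e-m1} and in divergence form for \eqref{e-m2}. The ellipticity constants do not depend on $t'$.

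The set $\{u^t>0\}$ contains a neighborhood of $\partial B_1$. It is connected, because \eqref{e-nondeg} excludes a positive interior local maximum of $u^t$. By the boundary H\"older estimate, $w\geq1/2$ in a neighborhood of $\partial B_1$ which does not depend on $t'$. The Harnack inequality then gives \eqref{e-strict}. Thus $u^t$ is an increasing family, and the corollary follows from Theorem \ref{t-2}(i) and Remark \ref{r-reg}. \qed

\end{document}
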